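\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{ext}{Theorem}
\renewcommand{\theext}{\Alph{ext}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\fu}{\mathfrak u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stress-energy tensor in the loop $O(2)$ model]{Convergence of the discrete stress-energy tensor\\ in the loop $O(2)$ model}
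\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chelkak, Glazman and Smirnov constructed a discrete stress-energy tensor for the critical loop $O(n)$ model on the honeycomb lattice. They conjectured that it has a Schwarzian scaling limit and proved this for the Ising model. We prove their conjecture for $n=2$, where no free-fermion solution is known. In every bounded simply connected domain, with empty or Dobrushin boundary conditions, the tensor divided by the square of the mesh converges to a non-zero multiple of the stress-energy tensor of central charge $c=1$. All multi-point correlations converge as well, and the trace vanishes in the limit.

The main step is an expansion of an arbitrary local field of the model in four fields of the Gaussian free field, with slowly varying coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

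The loop $O(n)$ model is a random family of disjoint cycles on the honeycomb lattice, with weight $n$ per cycle and $x$ per edge. For $n\in[0,2]$, Nienhuis \cite{Nie82} predicted that it is critical at $x_c(n)=(2+\sqrt{2-n})^{-1/2}$. At this point it should be described by a Conformal Field Theory \cite{BPZ84}, whose central charge $c$ grows from $0$ to $1$ with $n$. Such a theory is organised around its stress-energy tensor $T$, and $c$ is read off from the Schwarzian term in the transformation rule of $T$.

The search for $T$ on the lattice goes back to Kadanoff and Ceva \cite{KC71} and to Koo and Saleur \cite{KS94}. Hongler, Kyt\"ol\"a and Viklund \cite{HKV22} realised the Virasoro algebra on lattice fields of the Ising model and of the discrete free field. Chelkak, Glazman and Smirnov \cite{CGS} gave a geometric definition valid for every $n$: one differentiates the partition function in the angle of a single rhombus, along the integrable weights of \cite{Nie90}. Their Conjecture~T states that this observable, divided by the square of the mesh $\delta$, converges to $T$. They proved it for $n=1$, using discrete holomorphic fermions.

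At $n=2$ the loops are the level lines of an integer-valued Lipschitz function. Crossing estimates at $x_c(2)=1/\sqrt2$ are due to Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS21}. Much more has been learnt recently about large scales. Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM26} proved that the six-vertex height function converges to the Gaussian free field (GFF). Averous, Duminil-Copin, He, Lammers and Manolescu extended this to domains \cite{ADHLMa} and deduced that the loops of the $q=4$ random-cluster model converge to $\mathrm{CLE}_4$ \cite{ADHLMb}. For Lipschitz functions in smooth domains, convergence to the GFF was obtained in the preprints \cite{OAIa,OAIb}.

These results concern macroscopic observables and come with no rate of convergence. Conjecture~T asks for the term of order $\delta^2$ in the expectation of an observable attached to one edge. Moreover, at $n=2$ the limiting theory contains marginal fields, which have the same dimension as $T$ and are expected to produce logarithmic corrections. In this work we prove Conjecture~T for $n=2$.

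\subsection{Loop $O(2)$ model: observables and relations}

Throughout, $n=2$ and $x=1/\sqrt2$. We take the honeycomb lattice with one family of edges horizontal, and view its faces as the vertices of a triangular lattice of mesh $\delta$. For a lattice domain $\Omega$, let $Z^\varnothing_\Omega$ be the sum of $2^{\#\mathrm{loops}}x^{\#\mathrm{edges}}$ over loop configurations. Let $Z_\Omega^{b,b'}$ be the same sum over configurations that also contain a path between the boundary points $b$ and $b'$.

The two triangles containing the endpoints of an edge $e$ form a rhombus of angle $\pi/3$. Following \cite{CGS}, give this rhombus Nienhuis' weights of angle $\theta$. With $\vartheta=3\theta/4$ and $N=(1+\sin^2\vartheta+\sin\vartheta\cos\vartheta)/\sqrt2$, they are
\begin{gather*}
u_1=\tfrac1N\sin(\tfrac{3\pi}4-\vartheta),\qquad u_2=\tfrac1N\sin\vartheta,\qquad v=u_1\sin\vartheta,\\
w_1=u_1\cos\vartheta,\qquad w_2=u_2\sin(\vartheta-\tfrac\pi4).
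\end{gather*}
Here $u_1$ and $w_1$ are the weights of one and of two arcs around the corners of angle $\theta$, while $u_2$ and $w_2$ refer to the other corners. An arc between opposite sides has weight $v$, and the empty rhombus has weight $1$. At $\theta=\pi/3$ one recovers the original model. For $\mathfrak b=\varnothing$ or $\{b,b'\}$, put
\[
\la t_{e_1}\cdots t_{e_k}\ra_\Omega^{\mathfrak b}:=\frac1{Z^{\mathfrak b}_\Omega}\prod_{j}\big(\partial_{\theta_{e_j}}+c_{\rm edge}\big)Z^{\mathfrak b}_\Omega\,\Big|_{\theta\equiv\pi/3},
\]
where $c_{\rm edge}$ makes $\la t_e\ra$ vanish in infinite volume. The \emph{discrete stress-energy tensor} and its \emph{trace} at a face $w$ are
\[
\cT(w):=\tfrac13\sum_{e\in\partial w}\bar\rho_e^{\,2}\,t_e,\qquad \Theta(w):=\tfrac16\sum_{e\in\partial w}t_e,
\]
where $\rho_e$ is a unit complex number parallel to $e$.

It is shown in \cite{CGS}, by differentiating the Yang--Baxter equation, that the consecutive edges of a face satisfy $t_{e_4}-t_{e_1}=t_{e_2}-t_{e_5}=t_{e_6}-t_{e_3}$. This holds for each configuration outside the six triangles around the face, and hence inside correlations. Equivalently, for every finitely supported complex function $\xi$ on faces that vanishes near the boundary and the other insertions,
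\begin{equation}\label{eq:cons}
\sum_e \xi_e\,t_e=0,\qquad \xi_e:=\frac{\xi(q)-\xi(p)}{q-p},
\end{equation}
where $p$ and $q$ are the faces separated by $e$.

\subsection{Loop $O(2)$ model: convergence statements}

Let $D$ be a bounded simply connected domain with two distinct prime ends $b,b'$. Let $\varphi$ map $D$ conformally onto the upper half-plane, with $\varphi(b)=0$ and $\varphi(b')=\infty$, and let $\mathcal S\varphi$ be its Schwarzian derivative. Let $(\Omega_\delta,b_\delta,b'_\delta)$ be uniformly bounded lattice domains converging to $(D,b,b')$ in the Carath\'eodory sense. Write $w_\delta$ for the face containing $w$.

\begin{theorem}\label{thm:1}
There is a real constant $\mathcal C\neq0$, independent of the domain, such that, uniformly on compact subsets of $D$,
\begin{align*}
\delta^{-2}\la\cT(w_\delta)\ra^\varnothing_{\Omega_\delta}&\ \longrightarrow\ \mathcal C\cdot\frac{\mathcal S\varphi(w)}{12},\\
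\delta^{-2}\la\cT(w_\delta)\ra^{b_\delta,b'_\delta}_{\Omega_\delta}&\ \longrightarrow\ \mathcal C\cdot\left(\frac14\Big[\frac{\varphi'(w)}{\varphi(w)}\Big]^2+\frac{\mathcal S\varphi(w)}{12}\right).
\end{align*}
\end{theorem}

This is Conjecture~T at $n=2$, where $c=1$ and the parafermionic spin is $1/4$.

Let $\Phi_D$ be the GFF with covariance $G_D=(-\Delta_D)^{-1}$. Put $H=\fu+\sqrt{2/\pi}\,\Phi_D$, where $\fu=0$ for empty and $\fu=\frac1\pi\arg\varphi$ for Dobrushin boundary conditions. Consider the fields
\[
O_1={:}(\partial H)^2{:},\qquad O_2={:}(\db H)^2{:},\qquad O_3={:}|\partial H|^2{:},\qquad O_4={:}\cos 2\pi H{:}\,,
\]
whose correlations are defined in Section~\ref{sec:cont}. The stress-energy tensor of $H$ is $T=-\pi^2O_1$.

\begin{theorem}\label{thm:2}
For either boundary condition and distinct $w_1,\dots,w_k\in D$,
\[
\delta^{-2k}\la\cT(w_{1,\delta})\cdots\cT(w_{k,\delta})\ra_{\Omega_\delta}\ \longrightarrow\ \mathcal C^k\,\la T(w_1)\cdots T(w_k)\ra_D .
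\]
If at least one factor $\cT$ is replaced by $\Theta$, the limit is zero.
\end{theorem}

Both theorems rest on a result that does not use integrability. A \emph{local field} is any linear combination of modifications of the loop weights in a fixed finite set of faces; see Section~\ref{sub:local}. It is \emph{centred} if its expectation in infinite volume is zero.

\begin{theorem}\label{thm:3}
For a centred local field $S$, one of the following holds for all $D$, all $w\in D$ and both boundary conditions.
\begin{enumerate}
\item[(i)] $\la S(w_\delta)\ra_{\Omega_\delta}=O(\delta^{5/2})$.
\item[(ii)] There are non-zero vectors $A(R)\in\C^4$, depending only on $S$, with $A(\lambda R)-A(R)=o(|A(R)|)$ as $R\to\infty$ for every $\lambda>0$, such that
\[
\delta^{-2}\la S(w_\delta)\ra_{\Omega_\delta}=\sum_{j=1}^4A_j(1/\delta)\,\la O_j(w)\ra_D+o(|A(1/\delta)|).
\]
\end{enumerate}
\end{theorem}

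\begin{remark}
Theorem~\ref{thm:3} is proved by a blow-up argument. We divide $S$ by its own influence at distance $1/\delta$, show that every limit is a point insertion for the GFF, and classify such insertions. Two further arguments deal with the coefficient of $\cT$. A lattice version of the sum rule behind the $c$-theorem of Zamolodchikov and Cardy \cite{Zam86,Car88} shows that it converges. The parafermionic identity, differentiated under a bending of the boundary, shows that the limit is not zero. We do not compute $\mathcal C$, and we make no claim for other values of $n$.
\end{remark}

\medskip\noindent\textbf{Organisation of the paper.}
Section~\ref{sec:comb} contains the lattice estimates and defines a norm on local fields. Section~\ref{sec:macro} establishes the large-scale results that we need in rough domains. Section~\ref{sec:cont} treats the fields $O_j$ in the continuum. The three theorems are proved in Section~\ref{sec:conv}. The Appendix contains a reflection positivity argument used in Section~\ref{sec:macro}.

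\section{Combinatorial section}\label{sec:comb}

We write $B_r$ for a disc of radius $r$ and for its lattice approximation. Constants $c,C,\gamma>0$ do not depend on $\delta$, and we take $\gamma<1$.

\subsection{Spins, heights and link patterns}

A \emph{domain} is a finite connected set of faces with connected complement. A \emph{marked domain} $\Omega$ also carries spins $\pm1$ on the faces adjacent to it. The \emph{marked points}, where these spins change, cut the boundary into arcs. The domain walls of a spin configuration in $\Omega$ form loops and interfaces. The interfaces join the marked points in a non-crossing \emph{link pattern} $\pi$. Let $Z(\Omega,\pi)$ be the total weight of configurations with pattern $\pi$, let $Z(\Omega)=\sum_\pi Z(\Omega,\pi)$, and let $\P_\Omega$ be the resulting probability measure. We use two kinds of boundary conditions.

An \emph{outer pairing} $\alpha$ joins the marked points outside $\Omega$ without crossings. If $\alpha$ and $\pi$ together form $\ell(\alpha,\pi)$ cycles, set $Z(\Omega|\alpha)=\sum_\pi2^{\ell(\alpha,\pi)}Z(\Omega,\pi)$.

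An \emph{orientation} $o$ assigns an integer to each arc, even on the $+$ arcs, with a jump $\pm1$ at each marked point. Let $\P_{\Omega,o}$ be the law of the integer-valued $1$-Lipschitz function $h$ with these boundary values and weight $x$ for each pair of unequal neighbours. Write $\pi\sim o$ if $\pi$ only joins points with opposite jumps. Then $\P_{\Omega,o}$ is obtained from $\P_\Omega$ by conditioning on $\pi\sim o$ and giving the loops independent uniform jumps $\pm1$. The spins are $(-1)^h$. If $o$ takes only the values $0$ and $1$, every pattern is compatible with it.

The vectors $(\mathbf 1_{\pi\sim o})_o$ are linearly independent, because they contain a unitriangular minor \cite{KW11}. Their Gram matrix is $(2^{\ell(\alpha,\pi)})$. Therefore:
\begin{equation}\label{eq:linalg}
\text{$(z_\pi)_\pi$ is determined linearly by $\Big(\sum_{\pi\sim o}z_\pi\Big)_o$, and also by $\Big(\sum_\pi2^{\ell(\alpha,\pi)}z_\pi\Big)_\alpha$.}
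\end{equation}

We write $\Omega_\delta\to D$ if the domains are uniformly bounded and converge in the Carath\'eodory sense, and their marked points converge to distinct prime ends.

\subsection{Crossing estimates}

On a general graph, give a spin configuration the weight $2^{\#\text{clusters}}x^{\#\text{disagreeing edges}}$. Some spins may be fixed, and fixed vertices of equal sign may be \emph{wired}, that is, identified. Wiring all arcs of equal sign gives $\P_\Omega$, and wiring them according to $\alpha$ gives the model $Z(\Omega|\alpha)$. These weights are also the parity marginal of Lipschitz functions with values in $\Z/4\Z$, since each cluster chooses freely between two residues.

\begin{lemma}[cf.\ \cite{DGPS21}]\label{lem:fkg}
If every edge between free vertices lies in a triangle, the FKG lattice condition holds. Fixing more spins to $+$, or wiring more $+$ vertices, increases the measure. One identification changes probabilities by a factor of at most $2$.
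\end{lemma}

\begin{proof}
Take the mixed difference of the number of $+$ clusters in the spins at two vertices. It is non-negative if the vertices are not adjacent or have a common $+$ neighbour, and it is at least $-1$ otherwise. The same holds for $-$ clusters. Adjacent vertices have a common neighbour, so the total is at least $-1$, and this is compensated by the edge factor $x^{-2}=2$. Wiring two $+$ vertices halves the weight unless they are already connected, which is a tilt by an increasing function.
\end{proof}

\begin{ext}[{\cite[Theorems 1 and 2]{DGPS21}}]\label{thm:rsw}
Under any boundary conditions and for any $k>1$, the lattice annulus between radii $k$ and $2k$ contains a loop surrounding its hole with probability at least $c$.
\end{ext}

\begin{lemma}\label{lem:rsw}
Let $U$ be a neighbourhood of a connected polygonal graph $\Gamma$. Let $Q\subset U$ be a set of free faces whose neighbours in $U\setminus Q$ are fixed to $+$ and lie in at most two clusters. Whatever the model outside $Q$, with probability at least $c$ the $+$ faces of $Q$, together with $U\setminus Q$, contain a connected set following $\Gamma$. The constant depends only on the shape of $(U,\Gamma)$.
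\end{lemma}

\begin{proof}
Put $-$ spins outside $U$ and cover $\Gamma$ by small overlapping annuli. By Theorem~\ref{thm:rsw} and FKG, all of them contain $+$ circuits with probability at least $c$. Fixing $U\setminus Q$ to $+$ increases this probability. Up to a bounded number of identifications, the resulting measure on $Q$ is the smallest one allowed by the assumptions.
\end{proof}

We use two standard consequences. The first is \emph{shielding}. Suppose that $Q$ is as in the lemma, with $U$ an annulus of radii $r<R$. Then a $-$ path crosses $U$ within $Q$ with probability at most $C(r/R)^\gamma$. If $Q$ separates two regions and two models differ in only one of them, then both dominate a common model. Explore its $-$ clusters from that region in a monotone coupling. This makes the two models agree in the other region, except with probability $C(r/R)^\gamma$.

The second is that
\begin{equation}\label{eq:patterns}
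\liminf_{\delta\to0}\P_{\Omega_\delta}(\pi)>0\quad\text{for every $\pi$, if $\Omega_\delta\to D$.}
\end{equation}
Indeed, join the arcs as $\pi$ prescribes by monochromatic paths in disjoint tubes. Attach each path to its arc by a small circuit around a point of the arc.

A \emph{collar} is an annular piece of the lattice, of fixed macroscopic shape, with no fixed spins. Write $Z(X,Y)$ for the partition function when an arbitrary graph $X$ is attached inside the collar and $Y$ outside.

\begin{lemma}\label{lem:ratio}
One has $Z(X,Y)Z(X',Y')\le C\,Z(X,Y')Z(X',Y)$. In particular, changing $Y$ changes the law of the spins in $X$ by a bounded factor.
\end{lemma}

\begin{proof}
Let $E$ be the event that a fixed circuit in the middle of the collar is $+$. Up to a factor $2$, the quantity $Z(X,Y)\P^{X,Y}(E)$ is a function of $X$ times a function of $Y$. So it suffices to compare $\P^{X,Y}(E)$ with its value $\P^-(E)$ for $-$ spins on both sides of the collar. Monotonicity gives $\P^{X,Y}(E)\ge c\,\P^-(E)$. Given $E$, there are $-$ circuits on both sides of the middle one with probability at least $c$. Given the two extreme such circuits, $E$ has probability at most $C\,\P^-(E)$. Hence $\P^{X,Y}(E)\le C\,\P^-(E)$.
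\end{proof}

By shielding, $h$ modulo $4$ has an infinite-volume law $\P$ that does not depend on the exhaustion or on the constant boundary value. The same holds after any finite modification of the graph. The ratio of the modified and unmodified partition functions then converges too, since both factorise on the event that a fixed surrounding circuit has residue $0$. We denote this ratio by $\la\,\cdot\,\ra$. It is invariant under lattice symmetries. In particular, $c_{\rm edge}$ is well defined.

\subsection{Flower domains}

We use a variant of the flower domains of \cite{DM22}. Suppose that $B_{2r}$ has no fixed spins. Reveal the spins outside $B_r$, and follow each curve entering $B_r$ until it leaves $B_r$ or reaches $B_{r/2}$. Endpoints of the second kind are called \emph{tips}. The component of unrevealed faces containing the centre is a marked domain $F_r$, the \emph{flower}. Its marked points are at the tips. Revealing heights as well gives it an orientation. The \emph{outward flower} is defined by revealing $B_{r/2}$ and following the curves up to $\partial B_r$. A flower is \emph{$\eta$-good} if it has at most $1/\eta$ tips and they are at least $\eta r$ apart.

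\begin{lemma}\label{lem:flower}
The following hold for both explorations, whatever the spin model outside $B_{2r}$.
\begin{enumerate}
\item[(a)] For $K\ge2$, at least $j$ curve segments cross $B_r\setminus B_{r/K}$ with probability at most $K^{-c(j-4)}$.
\item[(b)] For every $\eps>0$ there is $\eta>0$ such that, for small $\delta$, the following has probability at least $1-\eps$. The flower is $\eta$-good, and the curve through each tip has on each side a disc of radius $\eta r$ within distance $\eps r$ of the tip.
\item[(c)] Given an $\eta$-good flower, the unexplored region joins the tips in any prescribed pattern with probability at least $c(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Reveal the crossing segments in cyclic order. After every second one, the remaining sector has the same spin on both sides. Two more segments require a crossing of the opposite spin, which by Lemma~\ref{lem:rsw} has probability at most $K^{-c}$.

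(b) This is Kesten's fence argument \cite{Kes87}. Condition on the starting side and on a single curve up to its tip $p$. For each dyadic $\rho\in(C\eta r,\eps r/C)$, ask for a $+$ circuit of radius comparable to $\rho$ beyond the target circle. Ask also for a $+$ path that starts from it and turns around $p$ at distance about $\rho$ until it meets the $+$ side of the curve. The curve does not touch the target circle before $p$, so Lemma~\ref{lem:rsw} applies and each scale succeeds with conditional probability at least $c$. The same holds on the $-$ side. One success on each side gives the two discs and keeps all other tips at distance at least $\eta r$ from $p$. Sum the probability of failure over the starting edges. The expected number of tips is bounded by (a), so the sum tends to $0$ with $\eta$.

(c) Between two consecutive tips, the revealed boundary has a single spin. Attach a path to it as in (b), and join these paths in disjoint tubes by Lemma~\ref{lem:rsw}.
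\end{proof}

\begin{lemma}\label{lem:ac}
Let $\Omega_\delta\to D\supset\overline B_{3r}$. For every $\eps>0$ there is $C$ such that $\P_{\Omega_\delta,o}(E)\le\eps+C\,\P(E)$ for all small $\delta$ and all events $E$ determined by the height differences in $B_{r/2}$.
\end{lemma}

\begin{proof}
Explore the outward flower. By \eqref{eq:patterns} and Lemma~\ref{lem:ratio}, the law of the revealed spins has bounded density with respect to their law under $\P$. The flower is $\eta$-good with probability at least $1-\eps$. Revealed loops have independent uniform jumps under both measures. Any admissible choice of jumps for the strands ending at tips is compatible with some outer pattern. By Lemma~\ref{lem:flower}(c), it has conditional $\P$-probability at least $c(\eta)$.
\end{proof}

\subsection{Local fields}\label{sub:local}

A \emph{state} of a domain $\Lambda$ is a choice of boundary spins together with a link pattern. The rest of the model sees $\Lambda$ only through the function $Z(\Lambda,\cdot)$ on states. A \emph{local field} $S$ is any complex function on the states of a fixed domain $\Lambda\ni0$ that is invariant under the global spin flip. Using $S$ in place of $Z(\Lambda,\cdot)$ defines $Z_S(\Omega,\pi)$ for $\Omega\supset\Lambda$. We set
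\[
\la S\ra_{\Omega,o}=\sum_{\pi\sim o}Z_S(\Omega,\pi)\Big/\sum_{\pi\sim o}Z(\Omega,\pi).
\]
In the same way, $S$ turns each of our measures $\P$ into a complex measure $\P^S$ on the configurations outside $\Lambda$. The fields $t_e$, $\cT$ and $\Theta$ are local and centred.

The \emph{influence} of $S$ at distance $r$ is
\begin{equation}\label{eq:M}
M_S(r):=\sup_{\Omega\supset B_r,\ \alpha}\ \frac1{Z(\Omega|\alpha)}\sum_\pi2^{\ell(\alpha,\pi)}|Z_S(\Omega,\pi)|.
\end{equation}
It is finite and non-increasing. A spin configuration outside $B_r$ induces an outer pairing. So for every event $E$ determined by these spins,
\begin{equation}\label{eq:dom}
|\P^S|(E)\le M_S(r)\,\P(E),
\end{equation}
where $\P^S$ is restricted to the heights outside $B_r$. Under $\P^S$, the loops outside $B_r$ still have independent uniform jumps. For several fields in disjoint discs, \eqref{eq:dom} holds with the product of the influences: apply \eqref{eq:M} to one disc at a time. By \eqref{eq:patterns}, the same bound holds for $\P^S_{\Omega_\delta,o}$ with $C\,\P_{\Omega_\delta}(E)$ on the right.

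Finally, decompose \eqref{eq:M} according to $F_r$, and use \eqref{eq:M} at radius $r/2$ when $F_r$ is not good. For $\eta=\eta(\eps)$ this gives
\begin{equation}\label{eq:rec}
M_S(2r)\le\eps M_S(r/2)+C(\eta)\sup_{F_r\ \eta\text{-good},\ \pi}\frac{|Z_S(F_r,\pi)|}{Z(F_r)} .
\end{equation}

\section{Heights and loops in rough domains}\label{sec:macro}

Flowers have fractal boundaries and many marked points, so we need scaling limits in this generality. The methods of Sections~\ref{sub:gff} and~\ref{sub:loops} are adapted from \cite{DKLM26,OAIa,OAIb,ADHLMb}. The only result that we take from those works is the following. We write $h(g)=\int hg$.

\begin{ext}[{\cite{OAIa}}]\label{thm:oai}
There is $\beta>0$ such that, in lattice approximations of a disc $D$ with zero boundary values, $h$ converges to $\beta\Phi_D$. The convergence holds in law and for all mixed moments of the variables $h(g)$, $g\in C_c^\infty(D)$.
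\end{ext}

By shielding, $h$ modulo $4$ then converges under $\P$ to the \emph{plane field}. This is $\beta$ times a whole-plane GFF, with an independent additive constant that is uniform modulo $4$.

\subsection{The free field}\label{sub:gff}

\begin{proposition}\label{prop:gff}
If $\Omega_\delta\to D$, then $h$ converges under $\P_{\Omega_\delta,o}$ to $H=\fu+\beta\Phi_D$, where $\fu$ is the bounded harmonic extension of $o$. Means and covariances converge as well.
\end{proposition}

The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:rs}
There is a dense set of triangles $K\Subset D$, with sides along the triangular lattice, for which the following holds. Let $f\in C_c^\infty(K)$, and let $g\in C^\infty_c(D\setminus\overline K)$ vanish near the three lines containing the sides of $K$. Then
\[
\E_{\Omega_\delta,o}\big[X e^{ih(g)}\big]\to0,\qquad\text{where}\quad X:=e^{ih(\Delta f)}-e^{-\beta^2\|\nabla f\|_2^2/2}.
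\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:gff}]
\emph{Moments.} Write $h=h'+h''$, where the bounded part $h'$ comes from the interfaces and $h''$ comes from the loops. Let $N(z,w)$ be the number of loops surrounding both $z$ and $w$. For constant boundary conditions, $N$ is stochastically increasing in the domain. Indeed, in the monotone coupling each outermost loop of the smaller domain lies inside an outermost loop of the larger one, and one iterates inside. Compare with a large disc. Khintchine's inequality and Theorem~\ref{thm:oai} bound the fourth moments of $h(g)$, and show that limiting covariances are at most $C+\beta^2G_{\rm disc}$. Let $H$ be a subsequential limit.

\emph{The Laplacian of $H$.} By Lemma~\ref{lem:rs} and continuity in $L^2$, the restriction of $\Delta H$ to $K$ has the same Gaussian law as that of $\beta\Delta\Phi_D$. It is also independent of $H$ outside $\overline K$. Consider a joint cumulant of $H(\Delta f_1),\dots,H(\Delta f_k)$. By a partition of unity, we may take the supports so small that some $K$ contains that of $f_1$ while $\partial K$ meets none of them. If $K$ contains all the supports, the cumulant is the Gaussian one. Otherwise it vanishes by independence. So $H=\beta\Phi+\mathfrak h$, where $\Phi$ is a GFF determined by $\Delta H$ and $\mathfrak h$ is a random harmonic function.

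Any $g$ can be written as $g'+\Delta f'$ with $g'=0$ near $\overline K$. It follows that $\operatorname{Cov}(H(\Delta f),H(g))=-\beta^2\int fg$ for all $f,g$. Thus $\Phi$ and $\mathfrak h$ are uncorrelated. Moreover, both $\E\mathfrak h(z)=\E H(z)$ and
\[
\operatorname{Cov}(\mathfrak h(z),\mathfrak h(g))=\operatorname{Cov}(H(z),H(g))-\beta^2G_Dg(z)
\]
are bounded harmonic functions of $z$.

\emph{Boundary values.} Let $z$ approach an unmarked prime end. By Beurling's estimate there is a fixed $r$ such that the component of $z$ in $\Omega_\delta\cap B_r(z)$ touches only one arc and misses the support of $g$. By shielding and \eqref{eq:patterns}, with probability tending to $1$ a path with the spin of this arc, attached to it, cuts $z$ off. On this event $h'(z)$ equals the boundary height, and $N(z,w)=0$ for $w$ in the support of $g$. Given the outermost loop around $z$ and $w$, the mean of $N(z,w)$ is at most one plus its mean in the large disc. Hence the two harmonic functions have boundary values $o$ and $0$ respectively. Therefore $\mathfrak h=\fu$.
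\end{proof}

\begin{lemma}
One has $\beta^2=2/\pi$.
\end{lemma}

\begin{proof}
This is the computation of Schramm and Sheffield \cite{SS13}, read backwards. Take boundary values $0,1$ on two arcs of a disc. Map it to the half-plane so that $\fu=\frac1\pi\arg z$, and stop the interface when it leaves the unit half-disc. Along a subsequence, the remaining marked domain converges in law. The limit is described by a map $g(z)=z+2t/z+\cdots$ onto the half-plane and by the image $W$ of the marked point. Both $t$ and $W$ are bounded, and $t+W^2\ge c$.

Apply Proposition~\ref{prop:gff} before and after the exploration. The mean gives $\E\arg(g(z)-W)=\arg z$. Expanding at infinity, we get $\E W=0$ and $\E W^2=4\E t>0$. Now use the law of total covariance and compare the coefficients of $\Im(1/z)\Im(1/w)$. This gives $\pi^{-2}\E W^2=\frac{\beta^2}{2\pi}\,4\E t$.
\end{proof}

\subsection{The loops}\label{sub:loops}

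With this value of $\beta$, the height gap of the GFF equals $1$. We use the uniqueness of two-valued sets in the following form.

\begin{ext}[\cite{ASW19,ALS20}]\label{thm:tvs}
Let $H=\fu+\sqrt{2/\pi}\,\Phi_D$ be coupled with a closed set $A$, such that $A\cup\partial D$ is connected, and with labels on the components of $D\setminus A$. Suppose that, given these data, $H$ is the sum of the labels and of independent zero-boundary fields in the components.
\begin{enumerate}
\item[(i)] If $\fu=0$ and the labels are $\pm1$, then $A$ is a function of $H$ and is a $\mathrm{CLE}_4$ carpet. Its loops are disjoint Jordan curves in $D$, and given $A$ the labels are independent and uniform.
\item[(ii)] If $\fu$ has boundary values $0,1$ on finitely many arcs and the labels are $0,1$, then $A$ is the union of the level lines of $H$ from the marked points. These are disjoint simple curves pairing the marked points.
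\end{enumerate}
\end{ext}

\begin{proposition}\label{prop:loops}
Let $\Omega_\delta\to D$, with boundary values in $\{0,1\}$. Jointly with $h$, the link pattern and the regions between the interfaces converge to those of the level lines of $H$. The loops meeting a given compact set converge, as curves, to the nested $\mathrm{CLE}_4$ loops of $H$ in these regions.
\end{proposition}

\begin{proof}
Let $A_\delta$ be the union of the interfaces. If there are none, let it be the set of points not surrounded by a loop. Pass to a joint subsequential limit $A$ in the Hausdorff metric. Each component of $D\setminus A$ is a Carath\'eodory limit of lattice domains with constant boundary value, so Proposition~\ref{prop:gff} applies in it. If two components come from one lattice domain, they are separated there by a crosscut of vanishing length. Shielding that crosscut makes their fields independent in the limit.

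By Theorem~\ref{thm:rsw}, a given point is almost surely not in $A$. The bound on $N$ from the previous proof then shows that small components contribute nothing to $H$. So Theorem~\ref{thm:tvs} identifies $A$, and we iterate inside the components.

By shielding, a point close to an arc lies with high probability in the region adjacent to that arc. So arcs that share a region in the limit also share one on the lattice. The two partitions of the arcs have the same number of blocks, hence they coincide.

Two $\mathrm{CLE}_4$ interiors have equal labels if they come from one lattice loop, and independent labels otherwise. By Theorem~\ref{thm:tvs}(i), each lattice loop therefore yields at most one interior. Lemma~\ref{lem:flower}(a) and \cite{AB99} give tightness of the curves in compact sets. Apply Lemma~\ref{lem:flower}(b) to a dense countable family of annuli. It shows that a limit curve has points of its interior arbitrarily near each of its points, so the curve lies in the boundary of that interior. It cannot run twice along a subarc, since two tips of some flower would then merge.
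\end{proof}

\begin{corollary}\label{cor:local}
For $r$ outside a countable set, the oriented flower $F_r$ converges under $\P$ jointly with $h$. The limit is a function of the plane field restricted to $B_{2r}\setminus B_{r/4}$. Given $F_r$ and the field outside $B_r$, the field in $F_r$ is a free field with the corresponding boundary values.
\end{corollary}

\begin{proof}
Work first in a large disc. For all but countably many $r$, almost surely no limit loop touches either circle without crossing it. Convergence of the loops then gives convergence of the flower, and the last assertion is Proposition~\ref{prop:gff}.

In particular, for a disc $B_\rho(z)$, the zero-boundary part of $H$ in $B_{\rho/2}(z)$ is independent of the loops outside $B_\rho(z)$ and the rest of $H$ taken together. The loops are a function of $H$. So their pieces outside $B_\rho(z)$ are almost surely unchanged when a smooth function supported in $B_{\rho/2}(z)$ is added to $H$. By a partition of unity, the pieces in a compact set are a function of the restriction of $H$ to any neighbourhood $U$ of that set.

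This function is $2$-periodic in $H$. Indeed, reversing the jump of a loop surrounding $U$ shifts $H|_U$ by $\pm2$ and keeps the loops, and given that loop the law of $H|_U$ is equivalent to its unconditional law. Finally, shielding transfers everything from large discs to the plane.
\end{proof}

From now on all radii avoid these countable sets.

\subsection{Stability under perturbations of the boundary}

The next lemma says that the microscopic shape of the boundary is invisible from the inside, even to the rarest events. For a state $s$ of $B_r$, let $Z(s,\Omega|\alpha)$ be the partition function with the inside of $B_r$ replaced by $s$.

\begin{lemma}\label{lem:stab}
Let $\Omega_\delta$ and $\Omega'_\delta$ converge to the same marked domain $D\supset\overline B_r$. Then, uniformly in $s$,
\[
\frac{Z(s,\Omega'_\delta|\alpha)}{Z(\Omega'_\delta|\alpha)}=(1+o(1))\,\frac{Z(s,\Omega_\delta|\alpha)}{Z(\Omega_\delta|\alpha)} .
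\]
\end{lemma}

\begin{proof}
Choose marked domains $\Omega''_\delta\subset\Omega_\delta\cap\Omega_\delta'$ that exhaust $D$ slowly. Fill $\Omega_\delta\setminus\Omega''_\delta$ with sectors of constant spin, each attached to its arc. Fix first the $+$ sectors and then the $-$ sectors. The intermediate domains also converge to $D$. Do the same for $\Omega'_\delta$. We may therefore assume that $\Omega'_\delta$ is obtained from $\Omega_\delta$ by conditioning on the event $J$ that certain spins are $+$.

Let $P$ and $P'$ be the two measures with outer pairing $\alpha$. We must show that $P^s(J)/P(J)\to1$ uniformly in $s$. By Lemma~\ref{lem:fkg}, $P^-(J)\le P^s(J)\le P^+(J)$, where $P^\pm$ has constant spins on a slightly larger disc $B$.

Let $E_\pm$ be the event that the innermost loop surrounding $B$ lies in a fixed disc $B'\Subset D$ and has spin $\pm$ on its outer side. This loop can be found by exploring from the inside. So monotonicity gives $P(J\,|\,E_+)\ge P^+(J)$ and $P(J\,|\,E_-)\le P^-(J)$. By Bayes' formula,
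\[
\frac{P'(E_-)}{P(E_-)}\le\frac{P^s(J)}{P(J)}\le\frac{P'(E_+)}{P(E_+)} .
\]
The measures $P$ and $P'$ are $\P_{\Omega_\delta}$ and $\P_{\Omega_\delta'}$ tilted by $2^{\ell(\alpha,\pi)}$. By Proposition~\ref{prop:loops}, $P(E_\pm)$ and $P'(E_\pm)$ have the same positive limit.
\end{proof}

\section{Correlation functions via the free field in continuum}\label{sec:cont}

\subsection{The fields of dimension two}

Let $H$ be the plane field or a field as in Proposition~\ref{prop:gff}. Let $H^\rho$ be the harmonic extension to $B_\rho(w)$ of the values of $H$ outside this disc. Put
\begin{gather*}
O_1^\rho=(\partial H^\rho(w))^2,\qquad O_2^\rho=\overline{O_1^\rho},\qquad O_3^\rho=|\partial H^\rho(w)|^2-c_0\rho^{-2},\\
O_4^\rho=\rho^{-2}\cos(2\pi H^\rho(w)),
\end{gather*}
where $c_0$ centres $O^\rho_3$ in the plane. As $\rho$ decreases to $\rho'$, the variables $H^\rho(w)$ and $\partial H^\rho(w)$ receive centred Gaussian increments that are independent of the field outside $B_\rho(w)$. The first increment has variance $\pi^{-2}\log(\rho/\rho')$, and the second is rotation invariant. So each $O_j^\rho$ is a martingale, and
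\[
\Big\la\prod_iO_{j_i}(w_i)\Big\ra:=\E\prod_iO^\rho_{j_i}(w_i)
\]
does not depend on small $\rho$. These are the usual correlation functions of the free field, see \cite{KM13}. Each $O_j$ has scaling dimension $2$.

Since $\partial_z\partial_wG_D=-\frac1{4\pi}\varphi'(z)\varphi'(w)(\varphi(z)-\varphi(w))^{-2}$, we find
\begin{equation}\label{eq:schw}
\la T(w)\ra_D=-\pi^2\la O_1(w)\ra_D=-\pi^2(\partial\fu(w))^2+\tfrac1{12}\mathcal S\varphi(w).
\end{equation}
For $\fu=\frac1\pi\arg\varphi$, the first term equals $\frac14(\varphi'/\varphi)^2$. In the plane, different fields $O_j$ are uncorrelated, and
\begin{equation}\label{eq:2pt}
\begin{gathered}
\la O_1(z)O_1(0)\ra=\frac1{2\pi^4z^4},\qquad\la O_3(z)O_3(0)\ra=\frac1{4\pi^4|z|^4},\\
\la O_4(z)O_4(0)\ra=\frac1{2|z|^4}.
\end{gathered}
\end{equation}

\subsection{A Liouville theorem for point insertions}

Let $H$ be the plane field. For a function $G$ of $H$ outside a neighbourhood of $0$, put $\nu_j(G)=\E[O_j^\rho(0)G]$ with $\rho$ small. By \eqref{eq:2pt}, the four functionals $\nu_j$ are linearly independent.

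\begin{proposition}\label{prop:liouville}
For a sequence $r\to0$, let $Y_r$ be an integrable function of $H|_{B_{2r}}$. Suppose that $\nu(G):=\E[Y_rG]$ does not depend on $r$, as long as $G$ depends only on the field outside $B_{2r}$. Assume that:
\begin{enumerate}
\item[(a)] $\nu(1)=0$, and $\nu$ is invariant under $H\mapsto-H$ and $H\mapsto H+1$;
\item[(b)] $\E[|Y_r|e^{c|H(g)|}]\le Cr^{-5/2}$ for all $g$ supported outside $B_{3r}$ with $\int g=0$, $\int|g|\le1$ and $\operatorname{Var}H(g)\le1$.
\end{enumerate}
Then $\nu$ is a linear combination of $\nu_1,\dots,\nu_4$.
\end{proposition}

\begin{proof}
The exponential moments in (b) show that $\nu$ is determined by its values on
\[
G=e^{2\pi imH(g_0)}H(g_1)\cdots H(g_k),\qquad \textstyle\int g_0=1,\quad\int g_i=0\ \ (i\ge1),\quad m\in\frac14\Z .
\]
By (a), these values vanish unless $m\in\Z$. Put $\rho=4r$. Given $H|_{B_\rho}$, the field outside $B_\rho$ is
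\[
a_0+\sum_{l\ge1}2\Re\big[a_l(\rho/z)^l\big]
\]
plus an independent centred Gaussian field with covariance
\[
\frac1{\pi^2}\Big(\log\frac{|z||w|}{\rho|z-w|}+\log\Big|1-\frac{\rho^2}{z\bar w}\Big|\Big).
\]
Here $a_l$ are the Fourier coefficients of $H$ on $\partial B_\rho$. By (b) and Fatou's lemma, $\E[|Y_r||a_l|^p]\le C_p\rho^{-5/2}$ for all $p$, uniformly in $l\ge1$.

The Gaussian integral shows that $\E[G\,|\,H|_{B_\rho}]$ equals $\rho^{2m^2}e^{2\pi ima_0}$ times a smooth function of $\rho^2$ and of the $\rho^la_l$, with derivatives of polynomial growth. Taylor's formula gives
\begin{align*}
\E[G\,|\,H|_{B_\rho}]={}&\rho^2\big(c_1(G)a_1^2+c_2(G)\bar a_1^2+c_3(G)|a_1|^2+c_4(G)\cos2\pi a_0\big)\\
&+(\text{a constant})+(\text{terms odd in }H)+\mathrm{Rem},
\end{align*}
where the $c_j(G)$ do not depend on $\rho$, and $|\mathrm{Rem}|\le C\rho^3(1+\sum_{l\ge1}2^{-l}|a_l|)^C$.

Multiply by $Y_r$ and take expectations. The constant term disappears by (a). So do the odd terms, because (a) allows us to replace $Y_r$ by its even part. The remainder contributes $O(\rho^{1/2})$. Thus $\nu$ is a pointwise limit of linear combinations of $c_1,\dots,c_4$, and so it lies in their span. The same argument applies to each $\nu_j$. Since these are linearly independent, they form a basis of that span.
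\end{proof}

\section{Convergence theorems}\label{sec:conv}

\subsection{Proof of Theorem~\ref{thm:3}}

Let $S$ be a centred local field supported in $B_{R_*}$. With radii measured in lattice units, put
\[
b_S(R):=\sup_{R_*\le r\le R}(r/R)^{1/2}\,r^2M_S(r).
\]
We may assume that $b_S>0$. Note that $2^{-1/2}b_S(R)\le b_S(R')\le4b_S(R)$ for $R'\in[R,2R]$. On the lattice of mesh $\delta$, the field $S_\delta:=\delta^{-2}S/b_S(1/\delta)$ satisfies
\begin{equation}\label{eq:growth}
M_{S_\delta}(r)\le r^{-5/2}\qquad\text{for }\delta R_*\le r\le1 .
\end{equation}

\begin{proposition}\label{prop:blowup}
Every sequence $\delta\to0$ has a subsequence for which there is $A\in\C^4$ with
\[
\la S_\delta\ra_{\Omega_\delta,o}\to\sum_jA_j\la O_j(0)\ra_{D,o}\qquad\text{whenever }\Omega_\delta\to D\ni0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} Fix a disc $\overline B_r\subset D$ and view $S_\delta$ as a function on its states. By \eqref{eq:M},
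\[
\sum_s|S_\delta(s)|\,Z(s,\Omega_\delta|\alpha)\le M_{S_\delta}(r)\,Z(\Omega_\delta|\alpha).
\]
So $Z_{S_\delta}(\Omega_\delta|\alpha)/Z(\Omega_\delta|\alpha)$ is bounded. By Lemma~\ref{lem:stab}, it changes by $o(1)$ if $\Omega_\delta$ is replaced by another approximation of $D$. The pattern probabilities converge to positive limits, by Proposition~\ref{prop:loops} and \eqref{eq:patterns}. Hence, by \eqref{eq:linalg}, the same two statements hold for $\la S_\delta\ra_{\Omega_\delta,o}$. The space of marked domains is separable. The Arzel\`a--Ascoli argument gives a subsequence and a continuous function $\tau$ such that $\la S_\delta\ra_{\Omega_\delta,o}\to\tau(D,o)$ whenever $\Omega_\delta\to D$.

\emph{Step 2: the plane.} Let $Y_r$ be the value of $\tau$ on the limiting oriented flower $F_r$ under $\P$. By Corollary~\ref{cor:local}, it is a function of $H$ on $B_{2r}\setminus B_{r/4}$.

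Let $G$ be a bounded continuous function of the field outside $B_r$, or of a flower of radius at least $r$ determined by the exploration of $F_r$. Decompose $\P^{S_\delta}$ according to this exploration. By the Markov property of the heights, its density with respect to $\P$ on good flowers is $\la S_\delta\ra_{F_r,o}$. The other flowers carry arbitrarily small mass, by \eqref{eq:dom} and Lemma~\ref{lem:flower}(b). Therefore
\begin{equation}\label{eq:Y}
\E^{S_\delta}[G]\to\E[Y_rG].
\end{equation}
So the $Y_r$ define a functional $\nu$ as in Proposition~\ref{prop:liouville}. Condition (a) holds because $S$ is centred and depends only on unoriented curves.

For (b), split $h(g)$ into two parts. The first comes from the loops outside $B_r$, and the second from the other curves. The second part is at most the number $k$ of segments crossing $B_{3r}\setminus B_r$. By \eqref{eq:dom}, the joint law of the first part and $k$ under $|\P^{S_\delta}|$ is at most $M_{S_\delta}(r/2)$ times their law under $\P$. Under $\P$, the number $k$ has exponential tails and $h(g)$ is Gaussian in the limit. Now \eqref{eq:growth} gives (b).

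Hence $\nu=\sum_jA_j\nu_j$. Apply \eqref{eq:Y} to functions of $F_r$, once with the radius $r$ and once with a much smaller radius. By Corollary~\ref{cor:local} this yields, almost surely,
\begin{equation}\label{eq:flowerformula}
\tau(F_r,o)=\E\Big[\sum_jA_jO_j^\rho(0)\,\Big|\,F_r,o\Big]=\sum_jA_j\la O_j(0)\ra_{F_r,o}.
\end{equation}

\emph{Step 3: a general domain.} Explore a small flower under $\P_{\Omega_\delta,o}$ and pass to a subsequential limit. By Lemma~\ref{lem:ac}, formula \eqref{eq:flowerformula} holds almost surely for this flower too. As in Step~2, the mean of its left-hand side is $\tau(D,o)$. By Proposition~\ref{prop:gff}, applied in $D$ and in the flower, the mean of its right-hand side is $\sum_jA_j\la O_j(0)\ra_{D,o}$.
\end{proof}

The functions $(D,o)\mapsto\la O_j(0)\ra_{D,o}$ are linearly independent, because their values on flowers determine the $\nu_j$. Fix four oriented domains on which they form an invertible matrix, together with lattice approximations. Define $A^S(1/\delta)\in\C^4$ by requiring $\delta^{-2}\la S\ra=\sum_jA_j^S(1/\delta)\la O_j(0)\ra$ in these four domains. Then $|A^S|\le Cb_S$.

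\begin{corollary}\label{cor:ope}
For centred local fields $S_1,\dots,S_k$ at distinct points, in the plane or in $\Omega_\delta\to D$,
\begin{equation}\label{eq:ope}
\delta^{-2k}\Big\la\prod_iS_i(w_{i,\delta})\Big\ra=\Big\la\prod_i\sum_jA^{S_i}_j(1/\delta)\,O_j(w_i)\Big\ra+o\Big(\prod_ib_{S_i}(1/\delta)\Big),
\end{equation}
locally uniformly in the points. Moreover, $A^S(R')-A^S(R)=o(b_S(R))$ uniformly in $R'\in[R,4R]$, and
\begin{equation}\label{eq:dich}
\text{either }\ b_S(R)=O(R^{-1/2}),\quad\text{or }\ b_S(R)\le C|A^S(R)|\ \text{ for all large }R.
\end{equation}
\end{corollary}

\begin{proof}
For one field in a domain, \eqref{eq:ope} follows by applying Proposition~\ref{prop:blowup} to any sequence that violates it. In general, explore disjoint flowers around the points. Given the exploration, the insertions factorise, both on the lattice and in the limit. Use the case of one field on good flowers and \eqref{eq:dom} on the others. The claim about $A^S(R')$ follows by viewing one lattice domain at two meshes, since each $O_j$ has dimension~$2$.

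Write $b=b_S$ and $A=A^S$. Good flowers form a precompact family. So \eqref{eq:rec}, \eqref{eq:linalg} and \eqref{eq:ope} give a constant $C_1$ such that
\begin{equation}\label{eq:MA}
R^2M_S(R)\le C_1|A(R)|+\tfrac1{64}b(R)\qquad\text{for large }R .
\end{equation}
Suppose that $R^{1/2}b(R)$ is unbounded. Then $b(R)\le2R^2M_S(R)$ for arbitrarily large $R$, and for these $R$ we get $b(R)\le4C_1|A(R)|$. For large $R$, this last inequality passes from $R$ to $4R$. Indeed, by \eqref{eq:MA},
\[
b(4R)\le\max\big\{\tfrac12b(R),\ 2C_1|A(R)|+\tfrac14b(R)\big\}\le3C_1|A(R)|\le4C_1|A(4R)| .
\]
This proves \eqref{eq:dich}.
\end{proof}

The two cases of \eqref{eq:dich} are the two cases of Theorem~\ref{thm:3}. In both of them
\begin{equation}\label{eq:apriori}
M_S(R)\le R^{-2+o(1)}.
\end{equation}

\subsection{The coefficient of $\cT$ converges}

Under a rotation by $\pi/3$ about a face, $\cT$ is multiplied by the same phase as $O_1$. The field $O_2$ gets the conjugate phase, while $\Theta$, $O_3$ and $O_4$ are invariant. Reflection in the horizontal axis conjugates both $\cT$ and $O_1$. So, without affecting Corollary~\ref{cor:ope}, we may take
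\[
A^{\cT}(R)=(a(R),0,0,0),\qquad A^\Theta(R)=(0,0,a_3(R),a_4(R)),
\]
with real entries.

\begin{proposition}\label{prop:cthm}
As $R\to\infty$, one has $b_\Theta(R)\to0$, and $a(R)$ has a finite limit $a_\infty$.
\end{proposition}

\begin{proof}
Work in the plane, in lattice units, and put
\[
\mathsf F(z)=\la\cT(z)\cT(0)\ra,\qquad\mathsf G(z)=\la\Theta(z)\cT(0)\ra,\qquad\mathsf H(z)=\la\Theta(z)\Theta(0)\ra.
\]
By symmetry, $\mathsf G(z)=\la\cT(z)\Theta(0)\ra$ as well. For smooth $\xi$ we have $\xi_e=\partial\xi-\bar\rho_e^{\,2}\,\db\xi+O(|\nabla^2\xi|)$. By \eqref{eq:dom} and \eqref{eq:apriori}, two-point functions of centred fields are $O(|z|^{-7/2})$. So, for $S=\cT$ or $\Theta$, relation \eqref{eq:cons} gives
\begin{equation}\label{eq:weak}
\sum_z\big\la\big(2\,\partial\xi\,\Theta-\db\xi\,\cT\big)(z)\;S(0)\big\ra=O(R_0^{-1/2})
\end{equation}
for every compactly supported $\xi$ that vanishes in $B_{R_0}$ and satisfies $|\nabla^2\xi|\le C|z|$.

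Let $\eta$ be a smooth radial non-increasing function, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Put $\eta_R(z)=\eta(z/R)$ and $\psi=z^3\bar z(\eta_R-\eta_{R_0})$, where $R>2R_0$. Apply \eqref{eq:weak} with $(\xi,S)=(\db\psi,\cT)$ and with $(\xi,S)=(\partial\psi,\Theta)$. Eliminating $\mathsf G$, we obtain
\[
\sum_z\mathsf F\,\db^2\psi=4\sum_z\mathsf H\,\partial^2\psi+O(R_0^{-1/2}).
\]
Since $\db^2(z^3\bar z)=0$ and $\partial^2(z^3\bar z)=6|z|^2$, this reads
\begin{equation}\label{eq:sumrule}
Q(R)+24\sum_z|z|^2(\eta_R-\eta_{R_0})\,\mathsf H(z)=Q(R_0)+O(R_0^{-1/2}),
\end{equation}
where
\[
Q(R)=\sum_{R\le|z|\le2R}\Big(-\mathsf F\,\db^2(z^3\bar z\eta_R)+4\mathsf H\,\big[\partial^2(z^3\bar z\eta_R)-6|z|^2\eta_R\big]\Big).
\]
By Cauchy's formula, $\int z^{-4}\,\db^2(z^3\bar z\eta)\,d^2z=-\pi$. So \eqref{eq:ope} and \eqref{eq:2pt} give a constant $\kappa>0$ such that
\[
Q(R)=\kappa\,a(R)^2+o(b_{\cT}(R)^2)+O(b_\Theta(R)^2).
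\]
In view of \eqref{eq:dich}, $Q(R)\ge-Cb_\Theta(R)^2-o(1)$.

In the first case of \eqref{eq:dich} for $\Theta$, we have $\mathsf H(z)=O(|z|^{-5})$. In the second case, \eqref{eq:2pt} gives $\mathsf H(z)\asymp b_\Theta(|z|)^2|z|^{-4}$ for large $z$, with a positive sign. Then \eqref{eq:sumrule} implies
\[
\sum_{j\le J}b_\Theta(2^j)^2\le C+C\,b_\Theta(2^J)^2 .
\]
As $b_\Theta\asymp|A^\Theta|$ and $A^\Theta$ varies slowly, the last term is negligible compared with the sum. So the series converges.

In both cases $b_\Theta\to0$ and $\sum_z|z|^2|\mathsf H(z)|<\infty$. By \eqref{eq:sumrule}, $Q(R)$ converges. By \eqref{eq:dich} for $\cT$, so does $a(R)^2$. If the limit is not zero, slow variation prevents $a(R)$ from changing sign.
\end{proof}

\subsection{The coefficient of $\cT$ does not vanish}

\begin{proposition}\label{prop:nonzero}
One has $a_\infty\ne0$.
\end{proposition}

\begin{proof}
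Suppose that $a_\infty=0$, so that $b_{\cT}$ and $b_\Theta$ both tend to $0$. The limits in Proposition~\ref{prop:blowup} are insensitive to bounded lattice translations, so they satisfy $t_e=\Theta+\Re(\rho_e^2\cT)$. By \eqref{eq:dich} for $t=t_e$, it follows that
\begin{equation}\label{eq:small}
M_t(R)=o(R^{-2}).
\end{equation}
We show that this contradicts the parafermionic identity.

\emph{Step 1: the identity.} Let $\Pi$ be a parallelogram made of lattice triangles. Its bottom and top sides have length $L$, its left and right sides have length $1$, and its bottom left angle is $\pi/3$. Let $b$ be the midpoint of the first edge of the bottom side.

For an edge $f$ of the triangular lattice with a chosen normal, sum over the configurations made of loops and a walk from $b$ to the midpoint of $f$. Weight each of them by an extra factor $\pm e^{3iW/4}$. Here $W$ is the winding of the walk, and the sign is $+$ if the walk arrives in the direction of the normal. Call the result the \emph{flux} $J(f)$. The Cauchy--Riemann relation for the parafermionic observable of spin $1/4$ says that the flux out of every triangle is zero \cite{Smi10,DGPS21}.

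For a rhombus with the weights of angle $\pi/3+\theta$, the relation of Ikhlef and Cardy \cite{IC09} (see also \cite{CGS}) reads
\begin{equation}\label{eq:IC}
\sum_fe^{\pm3i\theta/8}J_{\rm out}(f)=0 .
\end{equation}
Here $\pm\theta/2$ is the angle by which the side $f$ turns when the rhombus is opened with the directions of its diagonals fixed, and $W$ is still measured on the undeformed lattice. Both relations hold separately for each configuration outside the tile. So they remain true when another tile is modified.

For a boundary edge $z\neq b$, put $m(z)=Z^{b,z}_\Pi/Z^\varnothing_\Pi$ and $p(z)=e^{3iW(z)/4+i\pi/4}$. The values of $p$ on the bottom, right, top and left sides are $-i$, $e^{-i\pi/4}$, $e^{i\pi/4}$ and $i$. Summing over all triangles gives $\sum_zm(z)p(z)=e^{i\pi/4}$. The real part is
\begin{equation}\label{eq:mass}
m(\text{top})+m(\text{right})=1 .
\end{equation}
For $L=1$ both terms equal $1/2$, by symmetry. Passing from a larger $L$ to $L=1$ amounts to fixing the extra faces to the spin $+$ of the adjacent arc. This event is more likely under the all-plus boundary condition than under the Dobrushin one, so $m(z)$ increases with $L$. Hence, for all $L\ge1$,
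\begin{equation}\label{eq:half}
m(\text{first unit length of the top side})\ge\tfrac12 .
\end{equation}

\emph{Step 2: bending the boundary.} Let $\xi$ be a smooth vector field on $\Pi$ that vanishes near $b$. It stretches the edge dual to $e$ at the rate $\Re\xi_e$ and turns it at the rate $\Im\xi_e$. Assume that it stretches no boundary edge, and let $\chi(z)$ be the rate at which it turns the boundary edge $z$. Put $\theta_e=\frac2{\sqrt3}\Re\xi_e$. This is the rate of opening of the rhombus of $e$ that stretches its short diagonal at the rate $\Re\xi_e$.

Deform the single rhombus $e$. The total flux out of $\Pi$ then equals the flux out of this rhombus. By \eqref{eq:IC}, its derivative in $\theta$ at $0$ is $-\frac{3i}4\sum_f(\pm\frac12)J_{\rm out}(f)$. Multiply by $\theta_e$ and sum over $e$.

An infinitesimal deformation of a triangle is the sum of a rigid motion and of the three stretchings of its sides. So the coefficients $\pm\theta_e/2$ received by a side $f$ from one triangle add up to the turning rate of $f$, minus a number depending only on the triangle. This number drops out because the flux out of the triangle is zero. The inner edges then cancel in pairs. We obtain
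\begin{gather*}
\sum_zm(z)p(z)\big(I(z)+\tfrac{3i}4\chi(z)\big)=0,\\
\text{where}\quad I(z):=\sum_e\theta_e\big(\la t_e\ra_\Pi^{b,z}-\la t_e\ra_\Pi^\varnothing\big).
\end{gather*}
The quantity $I(z)$ is real. Taking the real part and using \eqref{eq:mass}, we get
\begin{equation}\label{eq:ward}
\Big|\sum_zm(z)\chi(z)\Im p(z)\Big|\le C\max_z|I(z)| .
\end{equation}

\emph{Step 3: choice of $\xi$.} Take a smooth function $\chi$ on $\partial\Pi$, constant near each corner, with $\oint\chi\,dz=0$ and the following properties.
\begin{itemize}
\item It vanishes on the bottom side and is non-negative on the left side.
\item It equals $1$ on the first unit length of the top side, and is at least $-C/L$ on the rest of that side.
\item On the right side, $|\chi|\le C/L$.
\end{itemize}
Such a function exists: let it vanish on the left side outside a segment of length $1/L$ at the top. Define $\xi$ on $\partial\Pi$ by $d\xi=i\chi\,dz$, with $\xi=0$ on the bottom side. Extend it smoothly so that, at each boundary point, its differential is multiplication by $i\chi$. Then $|\theta_e|\le Cd_e$, where $d_e$ is the distance from $e$ to $\partial\Pi$.

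By \eqref{eq:mass} and \eqref{eq:half}, the left-hand side of \eqref{eq:ward} is at least $\frac1{\sqrt2}(\frac12-\frac CL)$. We fix $L$ so large that this is positive.

Let $r_e\ge d_e$ be the distance from $e$ to $\{b,z\}$. Within distance $r_e$ of $e$, the two boundary conditions agree up to a spin flip, unless $r_e$ is comparable to the distance between two boundary arcs. In either case the component of $e$ in a disc of radius $cr_e$ touches at most one arc. By shielding, we can couple the two models near $e$ except with probability $C(d_e/r_e)^\gamma$, without revealing $B_{d_e/2}(e)$. Given the spins outside that disc, the expectation of $t_e$ is at most $M_t(d_e/2\delta)$ in absolute value; when $d_e=O(\delta)$ it is simply bounded. So \eqref{eq:small} gives a bounded function $\epsilon$, with $\epsilon(R)\to0$ as $R\to\infty$, such that
\[
|I(z)|\le C\sum_e\delta^2\,\epsilon(d_e/\delta)\,d_e^{\gamma-1}r_e^{-\gamma}.
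\]
The function $d^{\gamma-1}r^{-\gamma}$ is integrable on $\Pi$, uniformly in $z$. Hence $\max_z|I(z)|\to0$ as $\delta\to0$, which contradicts \eqref{eq:ward}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:1} and~\ref{thm:2}}

By Proposition~\ref{prop:cthm} and \eqref{eq:dich}, $b_{\cT}$ is bounded and $b_\Theta\to0$. So \eqref{eq:ope} shows that, in all correlations, $\delta^{-2}\cT$ converges to $a_\infty O_1$ and $\delta^{-2}\Theta$ converges to $0$. This is Theorem~\ref{thm:2} with $\mathcal C=-a_\infty/\pi^2$, and $\mathcal C\neq0$ by Proposition~\ref{prop:nonzero}. Theorem~\ref{thm:1} is the case $k=1$, by \eqref{eq:schw}.\qed

\appendix

\section{Reflection positivity and the proof of Lemma~\ref{lem:rs}}

The idea of moving pieces of the boundary by analytic continuation comes from \cite{OAIa,OAIb}, which build on \cite{DKLM26}. A rough boundary may cross a line infinitely often, so we cut the domain only along three segments and treat the pieces as abstract graphs.

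\medskip\noindent\emph{Step 1: reflection positivity.}
Work with heights modulo $4$ in the plane. An \emph{insertion} is a bounded local function, or a finite graph glued to one bank of a slit. Let $\vartheta$ be the reflection in a row of the triangular lattice, combined with complex conjugation. If $F$ is a product of insertions on one side of the row, then $\la F\,\vartheta F\ra\ge0$, as one sees by conditioning on the row.

Translation away from the row by two rows is a symmetric operator for this form. Its powers have bounded matrix elements by Lemma~\ref{lem:ratio}, so it is a contraction. Its square is therefore a positive contraction. Let $F$ and $G$ lie on opposite sides of the row, and let $F_s$ be $F$ moved away by a distance $s$ along the normal. By the spectral theorem,
\begin{equation}\label{eq:spectral}
\la F_s\,G\ra=\int e^{-sE}\,d\mu(E),\qquad|\mu|([0,\infty])\le\la F\,\vartheta F\ra^{1/2}\la G\,\vartheta G\ra^{1/2}
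\end{equation}
for $s$ a multiple of four rows. The right-hand side is holomorphic and bounded for $\Re s>0$.

By Theorem~\ref{thm:oai}, $h(\Delta f)$ and its reflection are independent Gaussian variables in the limit. So $\la X\,\vartheta X\ra\to0$ for every row at a positive distance from the convex hull of the support of $f$.

\medskip\noindent\emph{Step 2: cutting the domain.}
Let $L_1,L_2,L_3$ be the lines containing the sides of $K$, with outer normals $n_1,n_2,n_3$. Prolong the side on $L_1$ in both directions, and the side on $L_2$ beyond its vertex on $L_3$. We require that these three rays first leave $D$ at unmarked prime ends. Distinct parallel rays end at distinct prime ends, so this holds for a dense set of triangles.

Let $\mathcal N$ be the union of the $\eps$-neighbourhood of $K$ and of three corridors of width $2\eps$ along the rays. Each corridor is stopped when it first touches $\partial\Omega_\delta$. For small $\eps$, the set $\mathcal N$ misses the support of $g$. Fix on each end segment the height of the arc that it touches. The rest of $\Omega_\delta$ splits into three pieces, attached to $\mathcal N$ along three disjoint paths $K_1,K_2,K_3$. We number them so that, with positive gaps,
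\begin{itemize}
\item $L_1$ separates $K_1$ from $K_2$, $K_3$ and $\operatorname{supp}f$;
\item $L_2$ separates $K_2$ from $K_3$ and $\operatorname{supp}f$;
\item $L_3$ separates $K_3$ from $\operatorname{supp}f$.
\end{itemize}

Define an insertion $V_i$ as follows. Slit the plane along $K_i$ and glue the $i$th piece, with its boundary residues, to the bank facing $\mathcal N$. Include the factor $e^{ih(g_i)}$, where $g_i$ is the part of $g$ in this piece and $h$ is lifted from its boundary. On each half of the other bank, fix the spin opposite to that of the nearest end of $K_i$, and leave the residue free. In the resulting graph, the three corridors open into the plane.

Let $\widetilde V_i$ be the same insertion without the exponential factor, and with the boundary residues replaced by $0$ or $1$ according to their parity. Normalise both so that $\la\widetilde V_i\ra=1$. Given the spins, the weight with the $V_i$ is at most the weight with the $\widetilde V_i$ in absolute value. The latter defines a spin model as in Lemma~\ref{lem:fkg}. By Lemma~\ref{lem:ratio}, every fixed arrangement of disjoint translated or reflected copies of $X,V_1,V_2,V_3$ has bounded expectation as $\delta\to0$. Likewise, $\la\widetilde V_1\widetilde V_2\widetilde V_3\ra\ge c$.

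\medskip\noindent\emph{Step 3: moving the pieces.}
We claim that $\la XV_1V_2V_3\ra\to0$. Otherwise it has a non-zero limit along a subsequence. Suppose that a lattice line separates one insertion from the others by a positive gap. By \eqref{eq:spectral} and Montel's theorem, a subsequential limit is a holomorphic function of the normal displacement of this insertion, and it is non-zero at $0$. So the insertion can be moved arbitrarily far along the normal while the limit stays non-zero.

Move $V_1$ far along $n_1$, and then $V_2$ far along $n_2$. Next move $V_1$ far along $-n_2$, and then $V_2$ far along $-n_1$. Since $n_i\cdot n_j=-\frac12$ for $i\ne j$, the required separating line exists before each move. At the end, $V_1$, $V_2$ and $V_3$ all lie beyond $L_3$. By the Cauchy--Schwarz inequality, the expectation is now at most $C\la X\,\vartheta X\ra^{1/2}$, which tends to $0$. This contradiction proves the claim.

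\medskip\noindent\emph{Step 4: closing the gaps.}
Divide by $\la\widetilde V_1\widetilde V_2\widetilde V_3\ra$. The claim says that $\widetilde\E[\mathbf 1_EXe^{ih(g)}]\to0$. Here $\widetilde\E$ refers to the spin model on the glued graph, and $E$ is the event that no cluster joins two different prescribed residues.

Seen from the inside, this model differs from $\P_{\Omega_\delta}$ only through the three ends of the corridors. By Beurling's estimate, up to a fixed radius around each end, the inner side touches a single arc. By shielding, the two models can be coupled to agree beyond small paths that cut off the three ends, except with probability $C\eps^\gamma$. On the outer side, each end is enclosed by a path of the opposite spin attached to the other banks, again except with probability $C\eps^\gamma$. So no cluster with a prescribed residue passes from one end to another through the plane.

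On these events, $E$ coincides with $\{\pi\sim o\}$, and the variables $Xe^{ih(g)}$ can be taken equal in the two models. Therefore
\[
\limsup_{\delta\to0}\ \P_{\Omega_\delta}(\pi\sim o)\,\big|\E_{\Omega_\delta,o}[Xe^{ih(g)}]\big|\le C\eps^\gamma .
\]
Use \eqref{eq:patterns} and let $\eps\to0$.\qed

\end{document}
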